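\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\hh}{\mathcal H^1}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title[Crack growth without a preassigned path]{Vanishing viscosity for quasistatic crack growth\\ without a preassigned path}
\author{Claude}
\date{Autonomous unpublished manuscript}

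\begin{document}

\begin{abstract}
We prove that the viscous incremental scheme for a brittle crack in antiplane shear converges, up to subsequences, when the minimization runs over all connected cracks. The limit is a single $C^1$ arc. It obeys Griffith's criterion and an energy balance, and its path solves a Loewner equation that expresses the principle of local symmetry.
\end{abstract}

\maketitle

\section{Introduction}

We study the growth of a brittle crack in antiplane shear when nothing is known beforehand about its path. The body is homogeneous and isotropic, with toughness one, and is initially cut along a regular arc $\Gamma_0$ issuing from the boundary. Afterwards the crack may be any compact connected set $K\supset\Gamma_0$ of finite length. Thus it is free to kink, to branch, and to oscillate at every scale. Let $E(t,K)$ be the elastic energy at equilibrium under the loads acting at time $t$. We look for a left-continuous map $t\mapsto K(t)$ with the following properties:
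\begin{itemize}
\item[(a)] \emph{local stability:} for $t>0$ and all admissible $K'\supset K(t)$,
\[
E(t,K(t))\le E(t,K')+\ell+o(\ell)\qquad\text{as }\ell=\hh(K'\setminus K(t))\to0;
\]
\item[(b)] \emph{irreversibility:} $K(t)$ increases with $t$;
\item[(c)] \emph{energy balance:} the work of the loads equals the increment of $E+\hh(K)$ plus an explicit nonnegative amount dissipated in the jumps.
\end{itemize}
Moreover, the evolution should be a limit of viscous approximations. This excludes the premature jumps produced by global minimization in the model of \cite{FM,DT}.

Toader and Zanini \cite{TZ} obtained such a limit for cracks confined to a given $C^3$ arc, with an inequality in (c). For a given path, the balance and the description of the jumps are due to Knees, Mielke, and Zanini \cite{KMZ} and to Negri and Ortner \cite{NO}. Lazzaroni and Toader \cite{LT} let the path be unknown, but within a class of $C^{1,1}$ curves with an a priori bound on the curvature. Their approach was extended to piecewise regular sets in \cite{CL} and to planar elasticity in \cite{ALL}. In all these papers the class of cracks is chosen so that the energy release rate is continuous on it, which fails for general connected sets. Dal Maso, Rossi, Savar\'e, and Toader \cite{DRST} point out that the vanishing viscosity method has been confined to such special geometries. They turn instead to visco-energetic solutions, whose stability condition is still global, and obtain Griffith's criterion under the assumption that the tips move along regular paths.

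Here we remove the restriction on the path. The flow of \cite{TZ} is defined through a given path, so we use the incremental scheme of \cite{KMZ,ALL}, where the viscosity acts on the length:
\begin{equation}\label{scheme}
K_i\ \text{ minimizes }\ E(i\tau,K)+\hh(K\setminus K_{i-1})+\frac{\e}{2\tau}\hh(K\setminus K_{i-1})^2\ \text{ among all }K\supset K_{i-1}.
\end{equation}
Theorem \ref{main} describes all the limits as $\tau/\e\to0$, with $\e$ fixed or vanishing, until the crack comes close to the boundary of the region allotted to it (the loaded boundary, if the body is simply connected). No branch survives, no length is lost, and the energy release rates converge. For $\e\to0$ we obtain (a)--(c).

The theorem also identifies the path. Conditions (a)--(c) cannot do this, because in antiplane shear all smooth prolongations of a crack release the same energy to first order. We show that the scheme selects the solution of a Loewner equation with an explicit law for the driving function. This law is a weak form of the \emph{principle of local symmetry}, postulated by Barenblatt and Cherepanov \cite{BC}; see \cite{HK} for a formal derivation from a phase field model. Growth along field lines was studied in Loewner's formalism in \cite{CM}, and its equivalence with local symmetry and with maximal flux is discussed, at a formal level, in \cite{Dev}.

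The proof rests on a convexity property. Up to a smooth correction, the largest energy $V(\ell)$ that can be released by adding a length $\ell$ to a given crack is a convex function of $\ell$ (Proposition \ref{convex}). This comes from Bieberbach's inequality $|a_2|\le2$. It prevents the discrete energy release rate from dropping abruptly. The area theorem then excludes microstructure at the tip, and the sharp value of the correction determines the path. The use of optimal extensions of intermediate length is modelled on De Giorgi's variational interpolation. Energy release rates and stress intensity factors of irregular cracks were considered earlier, by other methods, in \cite{CFM,ChL}.

In Section \ref{s:uniq} we prove that the viscous evolution is unique when $\Gamma_0$ is $C^4$. In Section \ref{s:mono} we determine the quasistatic evolution completely for monotonically increasing loadings. In Section \ref{s:pls} we show that the curvature of the limit path is in general unbounded, so that the path lies outside the classes of \cite{LT,ALL}. As in \cite{TZ}, the initial crack has one tip. We do not treat several tips, nucleation, or planar elasticity, and we do not claim uniqueness for $\e=0$ under general loads.

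\section{Setting of the problem}

\subsection{The reference configuration and the cracks}
We identify $\R^2$ with $\C$. Let $\Om$ be a bounded connected open set with Lipschitz boundary. Let $\partial_D\Om\subset\partial\Om$ be closed and of positive length, and let $\partial_N\Om=\partial\Om\setminus\partial_D\Om$. The crack may grow in a simply connected Lipschitz domain $D\subset\Om$, whose boundary consists of an open arc $\Lambda\subset\partial_N\Om$ and a closed nondegenerate arc $\Sigma$. If $\Om$ is simply connected we may take $D=\Om$.

The initial crack $\Gamma_0$ is a simple $C^2$ arc with one endpoint on $\Lambda$ and all other points in $D$. Fix $0<d_0<\dist(\Gamma_0,\Sigma)$. The class $\K$ of \emph{admissible cracks} consists of all compact connected sets $K$ with
\[
\Gamma_0\subset K\subset\overline D,\qquad \hh(K)<\infty,\qquad\dist(K,\Sigma)\ge d_0 .
\]
Such sets are arcwise connected and are images of Lipschitz paths. By Go\l\k{a}b's theorem, $\hh$ is lower semicontinuous on $\K$ for the Hausdorff metric (see \cite[Chapter 3]{Fa}).

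We also use the larger class $\K^*$ of compact sets $K$ with $\Gamma_0\subset K\subset\overline D$, $K\cup\partial D$ connected, and $\dist(K,\Sigma)\ge d_0/2$. Convergence in $\K^*$ means Hausdorff convergence of $K\cup\partial D$, and $\K^*$ is sequentially compact.

\subsection{The loads and the energy}
We are given a boundary displacement $\psi\in W^{1,\infty}(0,T;H^1(\Om))$ and a traction $\beta\in W^{1,\infty}(0,T;L^2(\partial_N\Om))$ that vanishes on $\Lambda$. For $K\in\K^*$ we set
\[
E(t,K):=\min\Big\{\int_{\Om\setminus K}|\nabla u|^2dx-\int_{\partial_N\Om\setminus\Lambda}\beta(t)u\,d\hh\Big\},
\]
the minimum being taken over $u\in H^1_{\rm loc}(\Om\setminus K)$ with $\nabla u\in L^2$ and $u=\psi(t)$ on $\partial_D\Om$. Let $D_K$ be the component of $D\setminus K$ adjacent to $\Sigma$. It is simply connected. On the other components the minimizer $u_{t,K}$ is constant.

\subsection{Moving to a fixed domain}
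We refer to \cite{Po} for the classical theorems on conformal maps and to \cite[Chapters 3 and 4]{La} for Loewner's equation. Fix a conformal map $g_0$ of $D\setminus\Gamma_0$ onto the upper half-plane $\HH$ that sends $\Sigma$ to $\{x\in\R:|x|\ge1\}\cup\{\infty\}$. Let $g_K\colon D_K\to\HH$ be the conformal map with
\[
g_K=g_0+a(K)/g_0+O(|g_0|^{-2})\qquad\text{as }g_0\to\infty .
\]
We call $a(K)$ the \emph{capacity} of $K$, and we put $f_K=g_K^{-1}$ and $f_0=g_0^{-1}$.

Choose a closed Jordan region $L$, symmetric about $\R$ and disjoint from $g_0(\Sigma)$, that contains all the sets $\HH\setminus g_0(D_K)$. By reflection $g_K\circ f_0$ extends to a univalent function $h_K$ on $\C\setminus L$. The compact interval $I_K:=\R\setminus h_K(\C\setminus L)$ contains the image of the crack, apart from a fixed portion of $\Lambda$ or $\Gamma_0$ that we include by enlarging $L$. Fix a symmetric neighbourhood $O$ of $g_0(\Sigma)$ in the sphere whose closure misses $L$. We regard $h_K-{\rm id}$ as an element of the Banach space of bounded symmetric holomorphic functions on $O$. By Carath\'eodory's kernel theorem, $f_K$, $h_K$, $a(K)$, and $I_K$ depend continuously on $K$.

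If $K\subset K'$ and $\delta=a(K')-a(K)$, then $g_K(f_{K'}(\zeta))=\zeta-\int(\zeta-x)^{-1}d\mu(x)$ for a positive measure $\mu$ of mass $\delta$ on $I_{K'}$. Hence
\begin{equation}\label{nev}
|g_K(f_{K'}(\zeta))-\zeta|\le\delta/\im\zeta,\qquad\|h_{K'}-h_K\|\le C\delta .
\end{equation}

The function $U_K(t,\cdot):=(\partial_1-i\partial_2)(u_{t,K}\circ f_K)$ is holomorphic in $\HH$. By the Neumann condition it extends by reflection to $\C\setminus g_K(\Sigma)$, and it is real on $I_K$.

\begin{lemma}\label{smooth}
Near each $K\in\K^*$, the energy $E$ and the restriction of $U$ to a complex neighbourhood of $I_K$ are given by smooth functions of $(h,\psi(t),\beta(t))$, and $U$ is linear in the data. For $x\in I_K$, the derivative of $E$ with respect to $h$ in the direction $1/(h_K-x)$ is $-\pi U_K(t,x)^2$.
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth symmetric cut-off function, equal to $1$ near $g_K(\Sigma)$ and supported in $h_K(O)$. For $h$ close to $h_K$, the map $\Theta={\rm id}+\chi\,(h-h_K)\circ h_K^{-1}$ is a diffeomorphism of $\overline\HH$ equal to the identity near $I_K$. If $h=h_{K'}$, then $f_{K'}\circ\Theta\circ g_K$ maps $D_K$ onto $D_{K'}$ and is the identity near $\Sigma$. By conformal invariance, the minimum problem for $K'$ becomes the one for $K$, with the Dirichlet integral on $\HH$ replaced by the quadratic form of the matrix $\det\nabla\Theta\,(\nabla\Theta^T\nabla\Theta)^{-1}$. This matrix depends smoothly on $h$ in $L^\infty$ and is the identity near $I_K$. The first assertion follows from the Lax--Milgram lemma and interior estimates. Differentiating the matrix, we find that the required derivative is
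\[
-2\re\int_\HH\frac{\bar\partial\chi\;U_K^2}{\zeta-x}=-\int_\C\frac{\bar\partial\chi\;U_K^2}{\zeta-x}=-\pi U_K(t,x)^2,
\]
by the Cauchy--Pompeiu formula for $(1-\chi)U_K^2$.
\end{proof}

We denote by $H_K(t;\zeta,x)$ the derivative of $U_K(t,\zeta)$ in the direction $1/(h_K-x)$. It is continuous in all variables. Where $U_K(t,x)\ne0$ we set
\[
m_K(t,x):=\partial_\zeta U_K(t,x)/U_K(t,x).
\]
By compactness, the bounds given by Lemma \ref{smooth} are uniform on $\K^*$.

\subsection{The energy release rate}
For $F$ univalent in $\HH$ let $\phi_F(\zeta):=\im\zeta/|F'(\zeta)|$.

\begin{lemma}\label{univ}
For $x\in\R$ the function $y\mapsto\phi_F(x+iy)$ is nondecreasing; call $\phi_F(x)$ its limit as $y\to0$. Assume that $\phi_F(0)>0$, and put
\[
b_F(y):=\frac{F'(iy)}{2iy},\qquad P(F):=\liminf_{y\to0}\frac1{y^2}\log\frac{\phi_F(iy)}{\phi_F(0)}\in[0,\infty].
\]
\begin{itemize}
\item[(i)] There is $z_F\in\partial F(\HH)$ with $|F(iy)-z_F|\le y^2/(2\phi_F(0))$. As $y\to0$, the functions $(F(y\zeta)-z_F)/(y^2b_F(y))$ converge locally uniformly to $\zeta^2$.
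\item[(ii)] For every $\kappa>0$ there is $\eta\in(0,\kappa)$, independent of $F$, such that $\phi_F(iy_0)\le e^\eta\phi_F(0)$ implies
\[
\phi_F(\zeta)\le\Big(\frac{\im\zeta}{|\zeta|}+\kappa\Big)\phi_F(0)\qquad\text{for }\zeta\in\overline\HH,\ 0<|\zeta|\le y_0/2 .
\]
\item[(iii)] If $P(F)\le N$ and $\phi_F(i)\le N\phi_F(0)$, then $b_F(y)$ has a limit $b_F\neq0$, and $|b_F(y)/b_F-1|\le C_N\,y\log(2/y)$ for $y\le y_N$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $y>0$, let $w=(\zeta-iy)/(\zeta+iy)$, and consider the univalent function on the unit disc
\[
\varphi(w)=\frac{F(\zeta)-F(iy)}{2iyF'(iy)}=w+a_2w^2+\cdots .
\]
A computation gives $p(y):=y\,\partial_y\log\phi_F(iy)=2-\re a_2$. By Bieberbach's theorem $p(y)\ge0$, with equality only if $F$ is an affine function of $\zeta^2$. This proves the monotonicity.

(i) The bound follows from $|F'(iy)|\le y/\phi_F(0)$. The rescaled functions form a normal family. For any limit of them $\phi$ is constant on the imaginary axis, so the limit is affine in $\zeta^2$. The normalization and the bound identify it.

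(ii) If this is false, we find counterexamples $F_j,\zeta_j$ with $\eta_j\to0$. After rescaling, $|\zeta_j|=1$, $\zeta_j\to\zeta$, and $\phi_{F_j}(0)=1/2$. As in (i), after rotations and translations, $F_j\to\zeta^2$. For every $y>0$ we get
\[
\limsup\phi_{F_j}(\zeta_j)\le\lim\phi_{F_j}(\zeta_j+iy)=\frac{\im\zeta+y}{2|\zeta+iy|}.
\]
Letting $y\to0$ gives a contradiction.

(iii) Write $\varphi(z^2)^{-1/2}=z^{-1}+\sum_{k\geq1} c_kz^k$, so that $c_1=-a_2/2$. The area theorem gives $\sum k|c_k|^2\le1$. Hence $\Delta(z):=\varphi(z^2)^{-1/2}-(z^{-1}-z)$ has Dirichlet integral at most $\pi(2+2\re c_1)=\pi p(y)$, and $|\Delta'(z)|\le\sqrt{p(y)}/(1-|z|^2)$. In the variable $\zeta$, with $z^2=w$,
\[
\frac{\Delta}{2iy}=\sqrt{\frac{b_F(y)}{F(\zeta)-F(iy)}}-\frac1{\sqrt{\zeta^2+y^2}},\qquad\frac{|dz|}{1-|z|^2}=\frac{1+|z|^2}{4|z|}\,\frac{|d\zeta|}{\im\zeta}.
\]
Since $P(F)\le N$, there are $y_j\to0$ with $p(y_j)\le(2N+1)y_j^2$ and $b_F(y_j)\to b$, where $|b|=1/(2\phi_F(0))$. In the limit, for a suitable branch, $Q(\zeta):=\sqrt{b/(F(\zeta)-z_F)}-1/\zeta$ satisfies $|Q'|\le\sqrt{2N+1}/\im\zeta$. Koebe's theorem gives $|F(i)-z_F|\ge|F'(i)|/2$, so $|Q(i)|\le1+\sqrt N$ and $|Q(iy)|\le C_N\log(2/y)$. The conclusion follows from $F'=2b\zeta(1-\zeta^2Q')(1+\zeta Q)^{-3}$.
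\end{proof}

We write $\phi_K$ for $\phi_{f_K}$ and $\phi_0$ for $\phi_{f_0}$, and define the \emph{energy release rate} by
\[
G(t,K,x):=\pi U_K(t,x)^2\phi_K(x),\qquad G(t,K):=\max_{x\in I_K}G(t,K,x).
\]
By monotonicity, $\phi_K(\zeta)$ is jointly upper semicontinuous for $K\in\K^*$ and $\zeta\in\overline\HH$. Thus $G$ is bounded, upper semicontinuous, and Lipschitz in $t$. At the tip of a smooth crack $G$ is the usual energy release rate, called $\kappa^2$ in \cite{TZ}.

Let $W_0$ be the image under $g_0$ of the tip of $\Gamma_0$. A square root centred at the tip opens $\Gamma_0$ into a $C^{1,1}$ curve. The Kellogg--Warschawski theorem then gives
\begin{equation}\label{init}
f_0'(W_0+\zeta)/(2\zeta)\to b_0\ne0\quad\text{as }\zeta\to0,\qquad\text{while}\quad\phi_0(x)=0\ \text{ for }x\in\R\setminus\{W_0\}.
\end{equation}
For the second assertion, note that by Lemma \ref{univ}(i) the inequality $\phi_0(x)>0$ forces $D\setminus\Gamma_0$ to contain small annular sectors, centred at $f_0(x)$, with opening close to $2\pi$. This is possible only at the tip.

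When a crack grows along an arc, $g_K$ solves Loewner's equation
\begin{equation}\label{loew}
\partial_ag=1/(g-\lambda),
\end{equation}
where $a$ is the capacity and $\lambda(a)\in\R$ is the image of the tip. By Lemma \ref{smooth}, $\partial_aE=-\pi U(\lambda)^2$ and $\partial_aU=H(\cdot,\lambda)$. For a fixed point $z$, with $Z=X+iY:=g(z)-\lambda$, we have
\begin{equation}\label{flow}
\partial_a\re g(z)=\frac X{|Z|^2},\quad\partial_aY^2=-\frac{2Y^2}{|Z|^2},\quad\partial_a\log g'(z)=-\frac1{Z^2},\quad\partial_a\log\phi(g(z))=-\frac{2X^2}{|Z|^4}.
\end{equation}
If the arc is a segment, then $f$ is analytic at $\lambda$, with $f'(\lambda)=0$ and $|f''(\lambda)|=1/\phi(\lambda)$. A further length $\rho$ is mapped by $g$ to an analytic arc orthogonal to $\R$, of height $y$ with $y^2/2\sim\phi(\lambda)\rho$, whose capacity is $\sim y^2/2$. Hence, in terms of the length,
\begin{equation}\label{poly}
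\partial_\rho a=\phi(\lambda),\qquad\partial_\rho h=\phi(\lambda)/(h-\lambda),\qquad\partial_\rho E=-G(t,K,\lambda).
\end{equation}

Let $K\subset K'$ belong to $\K$, let $\ell=\hh(K'\setminus K)$, and let $\kappa>0$. Then $K'$ is a limit in $\K^*$ of \emph{polygonal extensions} of $K$. These are obtained by growing finitely many segments one after the other, of total length at most $\ell+\kappa$, inside the $\kappa$-neighbourhood of $K'$. To construct them, take a finite set of points nearly dense in $K'\cap D$. Join the points in turn, by arcs of $K'$, to the union of $K\cup\partial D$ and the previous arcs. Replace each arc by an inscribed simple polygonal line, slightly prolonged if necessary, and stopped at its first contact with the set already built. Along each segment \eqref{poly} holds, unless the segment lies outside $D_K$ for the current crack $K$; then nothing changes, and we read $\phi=G=0$. Therefore
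\begin{equation}\label{upper}
E(t,K)-E(t,K')\le\ell\,\sup\{G(t,K''):K''\in\K^*,\ K\subset K''\subset\{\dist(\cdot,K')\le\kappa\}\}.
\end{equation}
The same approximation, \eqref{flow}, and the Cauchy--Schwarz inequality give, for $z\in D_{K'}$ and $\delta=a(K')-a(K)>0$,
\begin{equation}\label{pick}
\phi_{K'}(g_{K'}(z))\le\phi_K(g_K(z))\exp\Big(-\frac2\delta\big(\re g_{K'}(z)-\re g_K(z)\big)^2\Big).
\end{equation}
In particular, if $K\in\K$, $x\in I_K$, and $\phi_K(x)>0$, then the endpoint of the curve $y\mapsto f_K(x+iy)$ belongs to $K$. Otherwise it would lie on $\partial D$, and \eqref{pick} for $\Gamma_0\subset K$ would contradict \eqref{init}.

\subsection{Optimal extensions of a crack}
Fix $t$ and $K\in\K$. For $0\le\ell<\dist(K,\Sigma)-d_0$ let
\[
V(\ell):=\max\{E(t,K)-E(t,K'):K'\in\K,\ K'\supset K,\ \hh(K'\setminus K)\le\ell\}.
\]
The maximum is attained, by Go\l\k{a}b's theorem and the continuity of $E$.

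\begin{proposition}\label{convex}
There is a constant $C$, independent of $t$ and $K$, such that $V(\ell)+C\ell^2$ is convex. We have $V'(0+)=G(t,K)$, and every optimal crack $\hat K$ for $V(\ell)$, $\ell>0$, satisfies
\begin{equation}\label{envelope}
V'(\ell-)\le G(t,\hat K)\le V'(\ell+).
\end{equation}
Suppose that $V$ is twice differentiable at $\ell$ and $V'(\ell)>0$. Let $x$ be a maximum point of $G(t,\hat K,\cdot)$, let $m=m_{\hat K}(t,x)$, and let $F(\zeta)=f_{\hat K}\big(x+\zeta/(1+m\zeta/2)\big)$. Then
\begin{equation}\label{second}
\frac{V''(\ell)}{V'(\ell)}\ge\phi_{\hat K}(x)\Big(2P(F)+\frac32m^2+2\frac{H_{\hat K}(t;x,x)}{U_{\hat K}(t,x)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $G=G(t,\hat K)$. We first shorten $\hat K$ and claim that, for $\ell>0$,
\begin{equation}\label{short}
V(\ell-\rho)\ge V(\ell)-G\rho-o(\rho)\qquad\text{as }\rho\downarrow0 .
\end{equation}
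This is clear if $\hh(\hat K\setminus K)<\ell$. Otherwise we parametrize $\hat K$ by a Lipschitz path starting in $K$. Adding to $K$ an initial part of this path, we obtain admissible cracks $K_\rho\subset\hat K$ with $\hh(\hat K\setminus K_\rho)=\rho$. They converge to $\hat K$, and \eqref{short} follows from \eqref{upper} and upper semicontinuity. The same argument shows that $V$ is Lipschitz, and \eqref{upper} gives $V(\ell)\le G(t,K)\ell+o(\ell)$.

Next we lengthen $\hat K$, assuming $G>0$. For $k\in\R$ let $F(\zeta)=f_{\hat K}(x+\zeta/(1+k\zeta))$. By Koebe's distortion theorem, $\phi_F(0)=\phi_{\hat K}(x)$ and $z_F$ is the endpoint of $y\mapsto f_{\hat K}(x+iy)$, so $z_F\in\hat K$. For small $y$ we may therefore add to $\hat K$ the arc $F((0,iy])$, whose length is $\rho\sim y^2/(2\phi_{\hat K}(x))$. In the coordinate $g_{\hat K}-x$ this is a circular arc, and the normalized map of its complement in $\HH$ onto $\HH$ is
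\[
\zeta\mapsto\frac{j'(-k)}{j(1/\zeta-k)-j(-k)}+\frac{j''(-k)}{2j'(-k)},\qquad j(v):=\frac v{\sqrt{1+y^2v^2}} .
\]
We read off that the capacity and the image of the tip satisfy
\[
\frac{da}{dy}=\frac y{(1+k^2y^2)^3},\qquad\lambda=x+\frac{3ky^2}{2(1+k^2y^2)}.
\]
Denoting by $U_y$ the function $U$ of the extended crack, we get
\[
-\frac{dE}{d\rho}=\frac{\pi U_y(\lambda)^2\,\phi_F(iy)}{(1+k^2y^2)^3},\qquad U_y(\lambda)=U(x)\Big(1+\frac32km\,y^2+\frac{H(x,x)}{2U(x)}y^2+o(y^2)\Big).
\]
Take first $k=0$. Then $U_y(\lambda)^2\ge U(x)^2-Cy^2$, $y^2\le C\rho$, and $\phi_F(iy)\ge\phi_F(0)$. So for small $\rho>0$
\begin{equation}\label{long}
V(\ell+\rho)\ge V(\ell)+G\rho-C_1\rho^2,
\end{equation}
with a uniform constant $C_1$. This is trivially true also if $G=0$.

Let $C>C_1$. If $V+C\ell^2$ were not convex, its difference with some affine function would have an interior maximum. At that point $V(\ell+\rho)\le V(\ell)+c\rho-C\rho^2$ for some $c$ and all small $|\rho|$. Then \eqref{short} gives $c\le G$, which contradicts \eqref{long}. This proves the convexity. The assertions on $V'$ follow from \eqref{short} and \eqref{long}.

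Finally take $k=m/2$, which maximizes $3km-3k^2$. For every finite $P\le P(F)$,
\[
-\frac{dE}{d\rho}\ge G\Big(1+\Big(P+\frac34m^2+\frac{H(x,x)}{U(x)}\Big)y^2-o(y^2)\Big).
\]
Integrating in $\rho$ and comparing with the Taylor expansion of $V$, we obtain \eqref{second}.
\end{proof}

\subsection{Regular driving functions}
Let $g_a$ solve \eqref{loew} with $\lambda=w(a)$, and let $f_a=g_a^{-1}$. We shall use the following theorem \cite{MR,Li}: if $|w(a)-w(a')|\le|a-a'|^{1/2}$, then the chain is generated by a simple curve which, apart from its starting point, lies in the initial domain. By composition, the same holds for Lipschitz $w$. The next lemma uses the backward flow, in the manner of \cite{Wo}. For $y>0$ put
\[
Z(v)=X(v)+iY(v):=g_{a-v}\big(f_a(w(a)+iy)\big)-w(a-v).
\]

\begin{lemma}\label{back}
{\rm(i)} If $|w(a)-w(a')|\le\kappa|a-a'|^{1/2}$ with $\kappa\le1$, then
\[
|X(v)|\le\max_{[a-v,a]}|w-w(a-v)|\le\kappa\sqrt v,\qquad\max\{v,\;y^2+2(1-\kappa^2)v\}\le Y(v)^2\le y^2+2v .
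\]
{\rm(ii)} Let the chain start from $g_0$, and let $w$ be Lipschitz with $w(0)=W_0$. Then $b(a):=\lim_{y\to0}f_a'(w(a)+iy)/(2iy)$ exists, is continuous and different from zero, and $b(0)=b_0$. Moreover $\phi_{f_a}(x)=0$ for $x\in\R\setminus\{w(a)\}$.
\end{lemma}

\begin{proof}
(i) By \eqref{flow}, $X(v)+w(a-v)$ always moves towards $w(a-v)$, so it stays in the range of $w$ on $[a-v,a]$. Also $(Y^2)'=2Y^2/|Z|^2\le2$. If $c<1$, at a first point where $Y^2=cv$ we would have $(Y^2)'\ge2c/(1+c)>c$, which is impossible. So $Y^2\ge v$, and then $(Y^2)'=2-2X^2/|Z|^2\ge2-2\kappa^2$.

(ii) For small $v$ we apply (i) with $\kappa=C\sqrt v$ and get $Z(v)=i\sqrt{y^2+2v}\,(1+O(\sqrt v))$. By \eqref{flow},
\begin{equation}\label{deriv}
f_a'(w(a)+iy)=f_{a-v}'\big(w(a-v)+Z(v)\big)\exp\int_0^vZ^{-2}.
\end{equation}
Put $b(a,y)=f_a'(w(a)+iy)/(2iy)$. Then \eqref{deriv} and Koebe's distortion theorem give
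\[
b(a,y)=b\big(a-v,\sqrt{y^2+2v}\big)\,e^{O(\sqrt v)}.
\]
Hence $b(a)$ exists for $a>0$, and it is the locally uniform limit of $b(a-v,\sqrt{2v})$ as $v\to0$. The choice $v=a$ and \eqref{init} give continuity at $0$.

For real $x\ne w(a)$, follow the real backward trajectory $X'=-1/X+w'(a-v)$, $X(0)=x-w(a)$. As long as $X\neq0$, \eqref{flow} gives
\[
\phi_{f_a}(x)\le\phi_{f_{a-v}}\big(w(a-v)+X(v)\big)\exp\Big(-\int_0^v2X^{-2}\Big).
\]
If $X\ne0$ up to $v=a$, we conclude by \eqref{init}. If $X$ vanishes first at $v_1$, then $X^2\le C(v_1-v)$ and the integral diverges.
\end{proof}

\section{Irreversible quasistatic evolution}

Let $\e>0$, let $\tau=T/N$ with $N$ a positive integer, and let $t_i=i\tau$ and $K_0=\Gamma_0$. Choose any solutions $K_i\in\K$ of \eqref{scheme}; they exist by Go\l\k{a}b's theorem. Put $\ell_i=\hh(K_i\setminus K_{i-1})$ and $s_i=\ell_1+\dots+\ell_i$. To follow the crack through the jumps we use, as in \cite{EM}, the parameter ``time plus length''. The \emph{discrete evolution} is the function of $r\ge0$ equal to $(t_i,s_i,K_i)$, where $i$ is the last index with $t_i+s_i\le r$. Dots denote derivatives with respect to $r$.

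\begin{definition}\label{def}
Let $\e\ge0$. A triple $(t(r),s(r),K(r))$, $0\le r\le R$, is an \emph{$\e$-evolution} if the following conditions hold.
\begin{itemize}
\item[(E1)] The functions $t$ and $s$ are nonnegative and nondecreasing, and $t(r)+s(r)=r$. The crack $K(r)\in\K$ is a simple $C^1$ arc, increasing with $r$, obtained by prolonging $\Gamma_0$ inside $D$ by the length $s(r)$. If $W(r)$ is the image of its tip under $g_{K(r)}$, then $\phi(r):=\phi_{K(r)}(W(r))$ is positive and continuous, and $\phi_{K(r)}$ vanishes at all other real points.
\item[(E2)] \emph{Griffith's criterion:} with $G(r):=G(t(r),K(r))$, for a.e.\ $r$
\[
\e\dot s=(G-1)^+\,\dot t,\qquad(1-G)^+\,\dot s=0 .
\]
\item[(E3)] \emph{Law of the path:} $a(r):=a(K(r))$ and $W(r)$ are Lipschitz, and for a.e.\ $r$
\[
\dot a=\phi\,\dot s,\qquad\dot W=\tfrac32\,m_{K(r)}(t(r),W(r))\;\dot a .
\]
\end{itemize}
\end{definition}

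The last product is understood to be zero where $\dot a=0$. At almost every other point $G\ge1$, so $U$ is bounded away from zero and $m$ is bounded. Our main result is the following.

\begin{theorem}\label{main}
Let $\e_n>0$, $\e_n\to\e\in[0,\infty)$, and $\tau_n/\e_n\to0$. Let $(t^n,s^n,K^n)$ be any corresponding discrete evolutions. A subsequence converges uniformly to a triple $(t,s,K)$, the cracks converging in the Hausdorff metric. Let $R>0$ be the first value of $r$ for which $t(r)=T$ or $\dist(K(r),\Sigma)=d_0$. Then $(t,s,K)$ is an $\e$-evolution on $[0,R]$, and $G(t^n,K^n)\to G(t,K)$ locally uniformly on $[0,R)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\e=0$, and for $0\le t\le t(R)$ let $r(t)$ be the first $r$ with $t(r)=t$. The map $t\mapsto K(r(t))$ is left-continuous and satisfies {\rm(a)--(c)}. More precisely, the total energy $\mathcal E(t)=E(t,K(r(t)))+\hh(K(r(t)))$ satisfies, for $t'<t''$,
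\[
\mathcal E(t'')+\int_{r(t')}^{r(t'')}(G-1)^+\dot s\,dr=\mathcal E(t')+\int_{t'}^{t''}\partial_tE(t,K(r(t)))\,dt ,
\]
and only the jumps contribute to the integral on the left.
\end{corollary}

\begin{proof}
By (E2), $t(r)$ is locally constant on the open set $\{G>1\}$. Hence $G(r(t))\le1$ for $t>0$, and \eqref{upper} gives (a). By Lemma \ref{smooth}, \eqref{loew}, and (E3), the derivative of $E(t(r),K(r))$ is $\partial_tE\,\dot t-G\dot s$. We integrate and use (E2).
\end{proof}

\begin{remark}
By a diagonal argument, the conclusion for $\e=0$ holds also if one lets first $\tau\to0$ and then $\e\to0$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: compactness.} Compare $K_i$ with $K_{i-1}$ in \eqref{scheme}. By \eqref{upper} we get $\ell_i\le C\tau_n/\e_n\to0$. Since $E$ is bounded and Lipschitz in $t$, we also get $\sum\ell_i\le C$. The Hausdorff distance between $K_i$ and $K_j$ is at most $|s_i-s_j|$. So a subsequence converges uniformly. On $[0,R]$ the limit satisfies $t+s=r$, and $K(r)\in\K$ is increasing and continuous.

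From now on we work on compact subsets of $[0,R)$ and with $n$ large. Let $V_i$ be the function $V$ for the time $t_i$ and the crack $K_{i-1}$. Then $K_i$ is optimal for $V_i(\ell_i)$, and $\ell_i$ maximizes $V_i(\ell)-\ell-\e_n\ell^2/(2\tau_n)$. Proposition \ref{convex} yields
\begin{gather}
\e_n\ell_i=\tau_n\,(G(t_i,K_i)-1)^+,\label{discG}\\
G(t_i,K_{i-1})-C\ell\le V_i'(\ell)\le G(t_i,K_i)+C(\ell_i-\ell)\quad\text{for a.e. }\ell\in(0,\ell_i).\label{discV}
\end{gather}
Consequently
\begin{equation}\label{mono}
G(t_i,K_i)+C(t_i+s_i)\ \text{ is nondecreasing in }i .
\end{equation}
Put $G^n(r)=G(t^n(r),K^n(r))$, $\Phi^n(r)=\max_{I_{K^n(r)}}\phi_{K^n(r)}$, and $G(r)=G(t(r),K(r))$. By Helly's theorem we may assume that $G^n\to G^\infty$ pointwise. The function $G^\infty+Cr$ is nondecreasing, and $G^\infty\le G$ by upper semicontinuity. By \eqref{discG},
\begin{equation}\label{rest}
\text{if $G(r)<1$, then $K^n$ is constant on a fixed neighbourhood of $r$ for large $n$.}
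\end{equation}

\emph{Step 2: a continuation argument.} We say that $\mathcal C(\bar r)$ holds if the following two statements are true on $[0,\bar r]$.
\begin{itemize}
\item[(C1)] The maps $g_{K(r)}$ solve \eqref{loew} with a driving function $W$ that satisfies (E3) and $W(0)=W_0$. The tip $\gamma$ is a Lipschitz function of $s$, with derivative $-b/|b|$, where $b$ is as in Lemma \ref{back}(ii).
\item[(C2)] $\Phi^n(r_n)\to\phi(r)$ whenever $r_n\to r\le\bar r$.
\end{itemize}
By \eqref{rest}, a function $W$ satisfying (E3) is Lipschitz with respect to $a$, with a uniform constant. Thus Lemma \ref{back}(ii) applies, and $\phi(r)=1/(2|b|)$.

Suppose that $\phi_{K(r)}$ vanishes at all real points except $W$, and let $\kappa>0$. By upper semicontinuity, on a neighbourhood of $r$ and for large $n$,
\begin{equation}\label{GPhi}
|G^n-\pi U_{K(r)}(t(r),W)^2\,\Phi^n|\le\kappa .
\end{equation}
It follows that, on a smaller neighbourhood, $\Phi^n(r_2)\ge\Phi^n(r_1)-\kappa$ for $r_1\le r_2$. Indeed, we use \eqref{rest} if $G(r)<1$, and \eqref{mono} with \eqref{GPhi} otherwise.

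With $r_1=0$, this and upper semicontinuity prove $\mathcal C(0)$. They also show that $\mathcal C(\bar r)$ holds if $\mathcal C(r)$ holds for all $r<\bar r$. In that case (C1) extends to $\bar r$ by continuity, $\phi$ is continuous on $[0,\bar r]$, and we let $r_1\uparrow\bar r$.

It remains to show that $\mathcal C(\bar r)$ implies $\mathcal C(r)$ for some $r>\bar r$. By \eqref{rest} we may assume that $G(\bar r)\ge1$. This case occupies Steps 3--8.

\emph{Step 3: there is only one active tip.} Fix a small absolute constant $\kappa$, and take $\eta$ from Lemma \ref{univ}(ii). Write $\bar W=W(\bar r)$ and $\bar\phi=\phi(\bar r)$. Choose $y_0$ with $\phi_{K(\bar r)}(\bar W+iy_0)<e^{\eta/2}\bar\phi$. Then choose an open interval $J\ni\bar W$, of length less than $y_0/4$, and an interval $\I=[\bar r,\bar r+\rho]$, so small that for $r\in\I$:
\begin{itemize}
\item $G(t(r),K(r),x)\le1/2$ for $x\in I_{K(r)}\setminus J$;
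\item for $x\in J$ we have $\phi_{K(r)}(x+iy_0)\le e^{\eta/2}\bar\phi$, and $U_{K(r)}(t(r),x)^2$ is within a factor $e^{\eta/4}$ of its value at $(\bar r,\bar W)$;
\item $\liminf G^n(r_n)\ge e^{-\eta/4}G(\bar r)$ whenever $r_n\to r$.
\end{itemize}
The last property follows from (C2), \eqref{GPhi}, and \eqref{mono}.

Let $W(r)$ be a maximum point of $G(t(r),K(r),\cdot)$, and let $\phi(r)=\phi_{K(r)}(W(r))$. Then $W(r)\in J$ and $e^{-\eta/2}\bar\phi\le\phi(r)\le e^{\eta/2}\bar\phi$. So Lemma \ref{univ}(ii) applies at $W(r)$, and it gives $G(t(r),K(r),x)\le G(\bar r)/2$ for every $x\ne W(r)$. By upper semicontinuity,
\begin{equation}\label{star}
t_n'\to t(r),\quad K_n'\to K(r),\quad\liminf G(t_n',K_n',x_n)>G(\bar r)/2\quad\Longrightarrow\quad x_n\to W(r).
\end{equation}
In particular $W$ is continuous on $\I$. It is constant where $a$ is constant.

Let $r_1<r_2$ in $\I$, with $\delta=a(r_2)-a(r_1)>0$. Put $\zeta=g_{K(r_1)}(f_{K(r_2)}(W(r_2)+i\sqrt\delta))$. By \eqref{nev}, $\im\zeta\le2\sqrt\delta$, and $|\zeta-W(r_1)|\le y_0/2$ if $\rho$ is small. Monotonicity, \eqref{pick}, and Lemma \ref{univ}(ii) give
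\[
1-\kappa\le\frac{\phi(r_2)}{\phi(r_1)}\le\Big(\frac{\im\zeta}{|\zeta-W(r_1)|}+\kappa\Big)\exp\Big(-\frac2\delta(W(r_2)-\re\zeta)^2\Big).
\]
Hence $\re\zeta$ is within $C\sqrt{\kappa\delta}$ of both $W(r_1)$ and $W(r_2)$, and
\begin{equation}\label{holder}
|W(r_2)-W(r_1)|\le C\sqrt\kappa\;(a(r_2)-a(r_1))^{1/2}.
\end{equation}
We take $\kappa$ so small that $C\sqrt\kappa\le1$.

\emph{Step 4: no microstructure forms.} Let $A(t,K,x)=\log(\pi U_K(t,x)^2)$. For $s\in(s_{i-1},s_i)$ put $\Xi^n(s)=(V_i''/V_i')(s-s_{i-1})$. On the steps corresponding to $\I$ we have $V_i'\ge1/2$, so $\Xi^n\ge-C$. If $x_{i-1}$ is a maximum point of $G(t_{i-1},K_{i-1},\cdot)$, Proposition \ref{convex} gives
\[
\log\frac{G(t_i,K_i)}{G(t_{i-1},K_{i-1})}\ge\int_{s_{i-1}}^{s_i}\Xi^n\,ds+A(t_i,K_{i-1},x_{i-1})-A(t_{i-1},K_{i-1},x_{i-1}).
\]
We sum these inequalities. By \eqref{star}, the points $x_{i}$ are uniformly close to $W(t_i+s_i)$. By Lemma \ref{smooth}, $\partial_tA$ is Lipschitz in $(h_K,x)$, uniformly for a.e.\ $t$. Let $r_*\le r_1<r_2$ belong to $\I$, and put
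\[
K_*=K(r_*),\quad W_*=W(r_*),\quad\delta=a(r_2)-a(r_*),\quad M=\max_{[r_*,r_2]}|W-W_*|.
\]
If $r_1^n\to r_1$ and $r_2^n\to r_2$, Fatou's lemma and \eqref{nev} yield
\begin{equation}\label{master}
\begin{split}
\liminf_n\log\frac{G^n(r^n_2)}{G^n(r^n_1)}\ge{}&\int_{s(r_1)}^{s(r_2)}\liminf_n\Xi^n\,ds+A(t(r_2),K_*,W_*)-A(t(r_1),K_*,W_*)\\
&-C(M+\delta)(r_2-r_1).
\end{split}
\end{equation}
In particular, $\liminf\Xi^n<\infty$ almost everywhere.

Call an interior point $r$ of $\I$ \emph{good} if it is the only point where $s(\cdot)$ takes the value $s=s(r)$, if $G^\infty$ is continuous at $r$, if all the $\Xi^n(s)$ are defined, and if $\liminf\Xi^n(s)<\infty$. Almost every value $s\in s(\I)$ corresponds to a good point.

Let $r$ be good, and pass to a subsequence along which $\Xi^n(s)$ tends to its lower limit. Take the optimal cracks $\hat K_n$ for $V_i(s-s_{i-1})$, with the points $x_n$ and the maps $F_n$ of Proposition \ref{convex}. Then $\hat K_n\to K(r)$. By \eqref{envelope} and \eqref{discV}, $G(t_i,\hat K_n,x_n)\to G^\infty(r)$, so $x_n\to W(r)$ by \eqref{star}. By \eqref{second}, $P(F_n)$ is bounded. Lemma \ref{univ}(iii) now shows that $b_{F_n}(y)\to b_{F_n}$ as $y\to0$, uniformly in $n$. Since the $F_n$ converge locally uniformly in $\HH$, we may exchange the limits. Using Koebe's distortion theorem to pass to vertical lines, we obtain
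\begin{equation}\label{bconv}
b_{F_n}\to b:=\lim_{y\to0}\frac{f'_{K(r)}(W(r)+iy)}{2iy},\qquad z_{F_n}\to\gamma(r):=\lim_{y\to0}f_{K(r)}(W(r)+iy).
\end{equation}
The second limit exists for every $r\in\I$, by Lemma \ref{univ}(i). Since $\phi_{\hat K_n}(x_n)=1/(2|b_{F_n}|)$, we conclude that
\begin{equation}\label{GG}
G^\infty(r)=G(r)\qquad\text{at every good point.}
\end{equation}
As $G^\infty\le G$ and $G$ is upper semicontinuous, $G$ and $\phi$ are continuous at good points. Near a good point we can therefore repeat the proof of \eqref{holder} with $\kappa$ as small as we please.

\emph{Step 5: the Loewner equation.} For each step with $\ell_i>0$ choose a polygonal extension of $K_{i-1}$ in the $1/n$-neighbourhood of $K_i$, of length at most $(1+1/n)\ell_i$. We require its final values of $E(t_i,\cdot)$ and $h$ to differ from those of $K_i$ by at most $\ell_i/n$. Let it grow at a constant speed $v_n\le1+1/n$ while $s$ runs over $[s_{i-1},s_i]$. Denote by $\lambda_n(s)$, $\tilde\phi_n(s)$, $\tilde G_n(s)$ the quantities $\lambda$, $v_n\phi(\lambda)$, $v_nG(t_i,\cdot,\lambda)$ of \eqref{poly}.

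The integral of $\tilde G_n$ over a step differs from $V_i(\ell_i)=\int V_i'$ by at most $\ell_i/n$. By \eqref{discV} and \eqref{GG} we get $\int\tilde G_n\,ds\to\int G\,ds$ over $s(\I)$. On the other hand, $\limsup\tilde G_n\le G$ a.e. So $\tilde G_n\to G$ in $L^1$, and a.e.\ along a subsequence. By \eqref{star}, $\lambda_n\to W$ a.e., and then $\tilde\phi_n\to\phi$ a.e. Passing to the limit in \eqref{poly}, we find
\[
\dot h=\frac{\phi\,\dot s}{h-W},\qquad\dot a=\phi\,\dot s\qquad\text{on }\I .
\]
Since $h_K$ determines $g_K$, the maps $g_{K(r)}$ form the Loewner chain driven by $W$. By \eqref{holder}, the chain is generated by the simple curve $\gamma$.

\emph{Step 6: the tangent.} Let $r_*<r$ with $\delta=a(r)-a(r_*)>0$, and put $z=g_{K_*}(\gamma(r))-W_*$. Let $\kappa'\le1$ be the H\"older constant of $W$, as a function of $a$, between these two points. Lemma \ref{back}(i), as $y\to0$, gives
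\begin{equation}\label{zz}
|\re z|\le\max_{[r_*,r]}|W-W_*|\le\kappa'\sqrt\delta,\qquad\delta\le(\im z)^2\le2\delta,\qquad z=i\sqrt{2\delta}\,(1+O(\kappa')).
\end{equation}
By Koebe's distortion theorem, $|\gamma(r)-f_{K_*}(W_*+i\sqrt{2\delta})|\le C\kappa'\delta$. With Lemma \ref{univ}(i), this shows that $\gamma$ is Lipschitz with respect to $a$, and hence to $s$. If $r_*$ is good, then $\kappa'\to0$ as $r\downarrow r_*$, so $\gamma(r)-\gamma(r_*)=-2b\delta+o(\delta)$ by \eqref{bconv}. Therefore
\begin{equation}\label{tangent}
d\gamma/ds=-2b\phi=-b/|b|\qquad\text{a.e.}
\end{equation}

\emph{Step 7: the law of the path.} Let $r_*$ be good and let $r>r_*$. We keep the notation $\delta$, $z$ and put
\[
X=\re z,\qquad\xi=W(r)-W_*,\qquad M=\max_{[r_*,r]}|W-W_*|,\qquad m=m_{K_*}(t(r_*),W_*).
\]
Let $H_*$ and $U_*$ be the values of $H$ and $U$ at the same point. In this step $o(1)$ denotes a quantity that vanishes with $r-r_*$, uniformly in $r_*$. We shall estimate $\phi(r)$ from both sides in the coordinate
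\[
\omega:=\Psi(g_{K_*}-W_*),\qquad\Psi(\zeta):=\zeta^2/(1-m\zeta/2)^2 .
\]
Note that $\Psi$ is univalent in $\HH$.

Consider a good point larger than $r_*$, with the maps $F_n$ of Step 4. The function $\omega_n=\Psi(g_{K^n(r_*)}-W_*)$ is univalent on a domain that contains $F_n(\HH)$ and, for large $n$, also $z_{F_n}$. The monotonicity in Lemma \ref{univ}, applied to $\omega_n\circ F_n$, gives
\[
\frac{\phi_{F_n}(iy)}{\phi_{F_n}(0)}\ge\frac{|\omega_n'(F_n(iy))|}{|\omega_n'(z_{F_n})|},\qquad\text{so that}\qquad P(F_n)\ge-\re\Big(b_{F_n}\frac{\omega_n''}{\omega_n'}(z_{F_n})\Big).
\]
By \eqref{second}, \eqref{bconv}, and \eqref{tangent}, for a.e.\ $s\in(s(r_*),s(r))$ we get
\[
\liminf_n\Xi^n\ge\frac d{ds}\log|\omega'(\gamma)|+\Big(\frac32m^2+2\frac{H_*}{U_*}+o(1)\Big)\frac{da}{ds}.
\]
Insert this in \eqref{master} with $r_2=r$, use $G^\infty(r)\le G(r)$, and let $r_1\downarrow r_*$. Then $G^\infty(r_1)\to G(r_*)$. Moreover $|\omega'(\gamma(r_1))|\to2\phi(r_*)$, by \eqref{zz} with $\kappa'\to0$. We also have $\log G=A+\log\phi$ and
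\[
A(t(r),K(r),W(r))=A(t(r),K_*,W_*)+2m\xi+2\frac{H_*}{U_*}\delta+o(1)(M+\delta).
\]
The terms containing $A$ and $H_*$ cancel, and we are left with
\begin{equation}\label{lower}
\log\frac{2\phi(r)}{|\omega'(\gamma(r))|}\ge\frac32m^2\delta-2m\xi-o(1)(M+\delta).
\end{equation}

For the upper bound, apply \eqref{pick} at the points $f_{K(r)}(W(r)+iy)$ and let $y\to0$. This gives $\phi(r)\le\phi_{K_*}(W_*+z)\,e^{-2(\xi-X)^2/\delta}$. Since $\Psi'(z)=2z(1-mz/2)^{-3}$ and $(\im z)^2\le2\delta$,
\begin{align*}
\log\frac{2\phi(r)}{|\omega'(\gamma(r))|}&\le\log\frac{\im z}{|z|}+3\log\Big|1-\frac{mz}2\Big|-\frac2\delta(\xi-X)^2\\
&\le-\frac{X^2}{4\delta}+\frac{X^4}{16\delta^2}-\frac32mX+\frac34m^2\delta+\frac38m^2X^2-\frac2\delta(\xi-X)^2 .
\end{align*}
We combine this with \eqref{lower}, recall that $|X|\le M\le\sqrt\delta$, and complete the squares:
\begin{equation}\label{squares}
\frac2\delta\Big(\xi-X-\frac{m\delta}2\Big)^2+\frac1{4\delta}(X-m\delta)^2\le\frac{X^4}{16\delta^2}+o(1)(M+\delta).
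\end{equation}
Since $X^4/\delta^2\le X^2/\delta$, this implies $\xi^2\le C\delta(M+\delta)$. Taking the maximum over the points between $r_*$ and $r$, we get $M\le C\delta$. The right-hand side of \eqref{squares} is therefore $o(1)\delta$, and
\[
W(r)-W(r_*)=\big(\tfrac32m+o(1)\big)\,(a(r)-a(r_*)).
\]
This relation extends to every $r_*\in\I$. Indeed, $W$ and $a$ are constant where $s$ is constant, and good points accumulate from the right at every point after which $s$ increases. Hence (E3), and with it (C1), holds on $\I$.

\emph{Step 8: proof of {\rm(C2)} on $\I$.} By Lemma \ref{back}(ii), $\phi$ and $G$ are continuous on $\I$. Let $r_n\to r\in\I$, and let $r_1$ be the first point of $\I$ with $s(r_1)=s(r)$. We claim that $\liminf G^n(r_1^n)\ge G(r_1)$ whenever $r_1^n\to r_1$. If $r_1=\bar r$, this follows from $\mathcal C(\bar r)$. Otherwise good points accumulate at $r_1$ from the left, and we use \eqref{GG} and \eqref{mono}.

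If $r_1<r$, apply \eqref{master} with $r_*=r_1$ and $r_2=r$, noting that $M=\delta=0$. In either case $\liminf G^n(r_n)\ge G(r)$. By upper semicontinuity $G^n(r_n)\to G(r)$, and \eqref{GPhi} gives (C2).

\emph{Step 9: conclusion.} We have proved $\mathcal C(r)$ for all $r<R$, and (C1) extends to $R$ by continuity. Since $W$ is Lipschitz in $a$, the curve $\gamma$ is simple and lies in $D$. Its unit tangent $-b/|b|$ is continuous, and it starts from the tangent $-b_0/|b_0|$ of $\Gamma_0$. Thus $K(r)$ contains a simple $C^1$ arc of length $\hh(\Gamma_0)+s(r)$. By Go\l\k{a}b's theorem the length of $K(r)$ is not larger. Being connected, $K(r)$ coincides with that arc, and (E1) holds.

By (C2) and \eqref{GPhi}, $G^n\to G$ locally uniformly on $[0,R)$. Summing \eqref{discG} and passing to the limit gives the first equation in (E2). The second follows from \eqref{rest}.
\end{proof}

\section{Uniqueness of the viscous evolution}\label{s:uniq}

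Suppose that $\Gamma_0$ is of class $C^4$ near its tip. The square root then opens it into a $C^{3,1}$ curve. By the Kellogg--Warschawski theorem, $\log(f_0'(W_0+\zeta)/\zeta)$ is $C^2$ up to the boundary near $\zeta=0$. Hence
\begin{equation}\label{c1}
\partial_\zeta\log\big(f_0'(W_0+\zeta)/\zeta\big)=c_1+O(|\zeta|).
\end{equation}
The constant $c_1$ is real, because the tangent to $\Gamma_0$ at $f_0(W_0+x)$ differs by $O(x^2)$ from the tangent at the tip.

\begin{theorem}\label{uniq}
Let $\Gamma_0$ be $C^4$ near its tip and let $\e>0$. Two $\e$-evolutions coincide on their common interval. Hence the discrete evolutions converge on $[0,R]$ as $\tau\to0$, without passing to subsequences.
\end{theorem}

\begin{proof}
By (E2), $\dot t$ is bounded away from zero, so we can use $t$ as the parameter. Then
\begin{equation}\label{ode}
\e\,da/dt=\phi\,(\pi U(W)^2\phi-1)^+ .
\end{equation}
Let $w(a)$ and $h(a)$ denote $W$ and $h_K$ as functions of the capacity, and let $\theta(a)$ be the first time at which the capacity equals $a$. Then, for a.e.\ $a$,
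\begin{equation}\label{sys}
h'=1/(h-w),\qquad w'=\tfrac32m(\theta(a),h,w).
\end{equation}
Here we may replace $m$ by the Lipschitz function $U\partial_\zeta U/\max\{U^2,c\}$ with $c>0$ small, since $G\ge1$ where the crack moves. As $\theta$ is monotone, $w'$ has bounded variation.

Mark a second evolution by tildes, fix $t$, and let $\alpha=\min\{a(t),\tilde a(t)\}$. Gronwall's lemma for \eqref{sys} gives
\begin{equation}\label{gron}
\sup_{[0,\alpha]}\big(\|h-\tilde h\|+|w-\tilde w|\big)+\int_0^\alpha|w'-\tilde w'|\le C\int_0^\alpha|\theta-\tilde\theta|\,da\le C\int_0^t|a-\tilde a|\,dt .
\end{equation}
The last inequality compares two expressions for the area between the graphs.

It remains to estimate $\phi$. Let $a=a(t)$ and $\mu(v)=w'(a-v)$, and let $Z=X+iY$ be the backward trajectory of the tip, that is, the case $y=0$ of Lemma \ref{back}. It satisfies $Z'=-1/Z+\mu$, $X=O(v)$, and $Z=i\sqrt{2v}+O(v)$, and $X$ and $Y^2$ are Lipschitz in $v$. By \eqref{flow},
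\[
\log\phi(t)=\log\phi_0(W_0+Z(a))-\int_0^a\frac{2X^2}{|Z|^4}\,dv,
\]
and the integrand is bounded. Define $\tilde\mu$ and $\tilde Z$ in the same way. The difference $\Delta=Z-\tilde Z$ solves $\Delta'=\Delta/(Z\tilde Z)+\mu-\tilde\mu$, with $1/(Z\tilde Z)=-1/(2v)+O(v^{-1/2})$. Hence
\[
|\Delta(v)|\le C\int_0^v\sqrt{u/v}\;|\mu-\tilde\mu|(u)\,du .
\]
The two integrands differ by at most $C|\Delta(v)|/v$, whose integral is at most $C\int_0^\alpha|\mu-\tilde\mu|$. By \eqref{c1}, on bounded parts of $\{|X|\le CY^2\}$ we have $|\partial_X\log\phi_0(W_0+Z)|\le C$ and $|\partial_Y\log\phi_0(W_0+Z)|\le CY$. So this function is Lipschitz in $(X,Y^2)$. Using the bounded variation of $w'$, we obtain
\[
|\log\phi(t)-\log\tilde\phi(t)|\le C|a(t)-\tilde a(t)|+C\int_0^\alpha|\mu-\tilde\mu|\le C|a(t)-\tilde a(t)|+C\int_0^\alpha|w'-\tilde w'| .
\]
Together with \eqref{ode} and \eqref{gron}, this gives $|d(a-\tilde a)/dt|\le C\sup_{[0,t]}|a-\tilde a|$. Hence $a=\tilde a$, and then $w=\tilde w$.
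\end{proof}

\section{Monotonically increasing loadings}\label{s:mono}

Assume that $\psi(t)=t\psi_0$ and $\beta(t)=t\beta_0$, with $\Gamma_0$ of class $C^2$.

\begin{proposition}
All $\e$-evolutions, for all $\e\ge0$, follow one and the same curve. Let $G_1(s)$ be the energy release rate for the load at $t=1$, after this curve has grown by the length $s$. For $\e=0$ the evolution is unique, and
\begin{equation}\label{explicit}
t(r)=\max_{0\le s'\le s(r)}G_1(s')^{-1/2}\qquad\text{whenever }s(r)>0 .
\end{equation}
Hence the discrete evolutions converge on $[0,R]$ as $\e\to0$ and $\tau/\e\to0$, without passing to subsequences.
\end{proposition}

\begin{proof}
The function $U$ is proportional to $t$, so $m$ does not depend on $t$. Thus \eqref{sys} is an autonomous Lipschitz system which does not involve $\e$, and it determines the curve.

Let $\e=0$. By (E2) and continuity, if $s(r)>0$, each length $s'\le s(r)$ is attained at some time $t'\le t(r)$ with $t'^2G_1(s')\ge1$. This gives ``$\ge$'' in \eqref{explicit}. Likewise, each time $0<t'\le t(r)$ is attained with some length $s'\le s(r)$ such that $t'^2G_1(s')\le1$. This gives ``$\le$'', also when $s(r)=0$. Together with $t+s=r$, these relations determine $t$ and $s$.
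\end{proof}

Formula \eqref{explicit} is the law known from \cite{KMZ,NO} for a given path. Here the path is part of the conclusion.

\section{Local symmetry and the curvature of the path}\label{s:pls}

Near the tip of a $C^4$ crack, in polar coordinates $(\varrho,\vartheta)$ with $\vartheta=0$ in the forward direction, the displacement has the expansion
\[
u=A_0+A_1\varrho^{1/2}\sin(\vartheta/2)+A_2\varrho\cos\vartheta+o(\varrho).
\]
The principle of local symmetry of \cite{BC} states that $A_2=0$ while the crack advances.

\begin{proposition}
Consider an $\e$-evolution with $\e\ge0$, and let $r_*<R$. Suppose that $K(r_*)$ is $C^4$ near its tip and that $s(r)>s(r_*)$ for $r>r_*$. Then $A_1\neq0$ at $r_*$, and after a further length $\ell$ the tangent has turned by the angle
\[
-3\,\frac{A_2}{A_1}\sqrt\ell+o(\sqrt\ell).
\]
In particular $A_2=0$ wherever the crack advances through a point near which its path is $C^4$. If $A_2\ne0$ when the crack starts to move, the path is not of class $C^{1,\alpha}$ for any $\alpha>1/2$.
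\end{proposition}

\begin{proof}
By (E2), $G(r_*)\ge1$. Let $b$, $c_1$, $U$, and $m$ refer to $r_*$, with $c_1$ as in \eqref{c1}. In terms of $\chi=((f-\gamma(r_*))/b)^{1/2}=\zeta+c_1\zeta^2/3+\cdots$ we have
\[
u=A_0+U\re\big(\chi+\tfrac12(m-\tfrac23c_1)\chi^2\big)+o(|\chi|^2),\qquad\chi=i(\varrho/|b|)^{1/2}e^{i\vartheta/2}.
\]
Hence $A_1\ne0$ and $A_2/A_1=(m-\frac23c_1)/(2|b|^{1/2})$.

By (E3), $w'$ tends to $\mu=\frac32m$ as the added capacity $\delta$ tends to zero. The backward trajectory of the tip therefore satisfies $X(v)=\frac23\mu v+o(v)$ and $Y(v)\sim\sqrt{2v}$ for $v\le\delta$. By \eqref{deriv}, the argument of $b$ increases by
\[
c_1Y(\delta)+\arg\frac{Z(\delta)}i+\im\int_0^\delta Z^{-2}+o(\sqrt\delta)=\Big(c_1-\frac\mu3-\frac{2\mu}3\Big)\sqrt{2\delta}+o(\sqrt\delta).
\]
The tangent is $-b/|b|$ and $2\delta\sim\ell/|b|$, so the formula follows.
\end{proof}

The case $A_2\ne0$ is the general one. For an example, take $D=\Om$ and $\partial_D\Om=\Sigma$, and let $\varpi$ be a symmetric conformal map of $\C\setminus g_0(\Sigma)$ onto the unit disc. For a real polynomial $p$, the function $t\re p(\varpi\circ g_0)$ is the equilibrium displacement for the crack $\Gamma_0$ and for its own trace on $\Sigma$. By varying $p$ we can prescribe $U(W_0)\neq0$ and $m$, and hence $A_2/A_1$, at will. Thus, even if $\Gamma_0$ is a segment, the crack selected by the unconstrained scheme has in general unbounded curvature.

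\end{document}
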